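\documentclass[a4paper, 12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Size}[1]{\left\lvert #1 \right\rvert}
\newcommand{\Span}[1]{\left\langle #1 \right\rangle}
\newcommand{\Set}[1]{\left\{ #1 \right\}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\up}{up}
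\DeclareMathOperator{\down}{down}
\DeclareMathOperator{\zero}{zero}
\DeclareMathOperator{\move}{move}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Automorphism towers are undecidable]
      {Undecidability of Automorphism Towers of\\
       Finite $p$-Groups of Class Two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finite group. Its automorphism tower is the sequence
\[
  G, \quad \Aut(G), \quad \Aut(\Aut(G)), \quad \dots
\]
H.~Wielandt proved in 1939 that the tower reaches a complete group if
the centre of $G$ is trivial.

We prove that in the presence of a centre the behaviour of the tower is
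undecidable, already for $p$-groups of class two. For every prime
$p > 3$ and every two-counter machine, we construct a finite special
$p$-group of exponent $p^{2}$ whose tower carries out the computation of
the machine, one instruction at each step. If the machine halts, the
tower reaches a complete group. Otherwise the orders of its terms
increase strictly.

Thus no algorithm decides whether the tower of a finite group is
eventually periodic, and the length of the towers that do terminate is
not bounded by any computable function of the order of the group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a finite group. There are two classical ways of building a
tower on $G$ out of its automorphisms.

The first one takes place in the symmetric group on the set $G$. The
normalizer of the regular representation is the holomorph $\Aut(G) G$,
and the normalizer of the holomorph is the multiple holomorph.
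A.~Caranti~\cite{Car18} showed how to study the latter, for $p$-groups
of class two, through equivariant bilinear maps with values in the
centre. He and C.~Tsang~\cite{CT} then proved that every finite group
embeds in the quotient of the multiple holomorph by the holomorph, for a
suitable group of class two. Still, a tower of normalizers inside a
finite group has to stop.

The second one is the \emph{automorphism tower}
\[
  \Aut^{0}(G) = G, \qquad \Aut^{n+1}(G) = \Aut(\Aut^{n}(G)),
\]
which is not confined to a group given in advance.
H.~Wielandt~\cite{Wie} proved that if $Z(G) = 1$, then the tower reaches
a \emph{complete} group, that is, a centreless group all of whose
automorphisms are inner. From there on it is constant. Towers of groups
with a centre are among the problems raised at the end of the book of
W.R.~Scott~\cite{Scott}. They need not reach a complete group, since the
dihedral group of order $8$ is isomorphic to its automorphism group.
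Problem~11.123 of the Kourovka Notebook~\cite{Kou} asks whether they can
contain infinitely many isomorphism types, or equivalently, whether they
can fail to be eventually periodic. See~\cite{Kas} for a mention of the
case of $p$-groups, and~\cite{GGJS} for a recent account.

More is known about the transfinite continuation of the tower.
S.~Thomas~\cite{Tho} proved that it terminates for every centreless
group, and J.D.~Hamkins~\cite{Ham} that it terminates for every group.
Y.~Halevi and I.~Kaplan~\cite{HK} have recently constructed centreless
groups of any infinite cardinality $\kappa$ with a tower of height
$\kappa^{+}$. Hamkins asks in~\cite{Ham-tall} whether the height of the
tower can be predicted by looking at the group. For infinite groups, he
and Thomas~\cite{HT} showed that the height can depend on the model of
set theory.

In this paper we show that prediction is impossible for finite groups
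too, because \emph{their towers can carry out arbitrary computations}.
Fix a prime $p > 3$. To every two-counter machine we attach, by an
explicit procedure, a finite special $p$-group $P$ of exponent $p^{2}$
with the following properties (Theorem~\ref{thm:main}).
\begin{itemize}
\item If the machine halts after $h$ steps, then $\Aut^{h+1}(P)$ is the
  first centreless term of the tower, which therefore reaches a complete
  group.
\item If the machine never halts, then the orders of the groups
  $\Aut^{n}(P)$ increase strictly.
\end{itemize}
It follows that it is undecidable whether the tower of a finite
$p$-group of class two reaches a complete group, and whether it is
eventually periodic. Moreover, no computable function of $\Size{P}$
bounds the length of the towers that terminate
(Corollary~\ref{cor:main}). The second property shows, along the way,
that the groups asked for in the Kourovka Notebook exist among the
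$p$-groups of class two. The exponent $p^{2}$ cannot be lowered to $p$
(Remark~\ref{rem:exponent}).

As in~\cite{Car18}, the key role is played by central automorphisms,
which are described by homomorphisms $G/[G,G] \to Z(G)$. We work with
semidirect products $G = \Hom(X, Y) \rtimes R$, where $X$ and $Y$ are
modules for an algebra $A$. In Section~\ref{sec:aut} we show that, under
suitable conditions, $\Aut(G)$ has the same form, with the pair $(X, Y)$
replaced by
\begin{equation}\label{eq:rule}
  \bigl( \Hom_{A}(Y, X)^{*},\ \Hom_{A}(X, Y) \bigr).
  \tag{$*$}
\end{equation}
The group $R$ keeps growing, but we never need to determine it. In
Section~\ref{sec:two} we show that a group of this form can be obtained
as the automorphism group of a $p$-group of class two.

In Section~\ref{sec:bimodule} we construct pairs that reproduce
themselves under the rule~\eqref{eq:rule}, while applying a prescribed
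functor to some data stored in $Y$. The idea is that of Kleene's
recursion theorem: $X$ is a device for reading $Y$, and $Y$ contains a
description of $X$. In Section~\ref{sec:machines} we choose the functor
so that it executes one instruction of a machine.

Sections~\ref{sec:prelim} and~\ref{sec:tools} contain the linear algebra
that we need. The encoding of modules by systems of subspaces goes back
to S.~Brenner~\cite{Bre}. Lemma~\ref{lemma:commutant} is a form of
Schur--Weyl duality in degree two, of the kind studied in~\cite{EK}. The
use of a graph to control the automorphisms of a group of class two is
due to H.~Heineken and H.~Liebeck~\cite{HL}, and the use of the $p$-th
power map for the same purpose can be found in~\cite{Car16}.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $p > 3$ is a prime and $k$ is the field with $p$ elements.
Algebras are associative $k$-algebras with $1$, and functors are
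$k$-linear. Modules are finite-dimensional, and are left modules unless
otherwise stated; $\md A$ is the category of $A$-modules. Unadorned
$\Hom$ and $\otimes$ of vector spaces are over $k$, and $M^{*}$ is the
dual of $M$. Maps are written on the left. A dash never denotes a
derived subgroup.

A \emph{brick} is a module whose endomorphism algebra is $k$. For
modules over two algebras $A_{1}, A_{2}$ one has
\begin{equation}\label{eq:tensor}
  \Hom_{A_{1} \otimes A_{2}}(M_{1} \otimes M_{2}, N_{1} \otimes N_{2})
  =
  \Hom_{A_{1}}(M_{1}, N_{1}) \otimes \Hom_{A_{2}}(M_{2}, N_{2}).
\end{equation}
In particular, a tensor product of bricks is a brick.

We will use the theorem of Eilenberg and Watts~\cite{Watts} in the
following form. Part~(1) is obtained from part~(2) by duality.

\begin{lemma}\label{lemma:watts}
  Let $\Ac, \Bc$ be finite-dimensional algebras, and let
  $\Phi : \md \Ac \to \md \Bc$ be a functor.
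  \begin{enumerate}
  \item If $\Phi$ is left exact, then $\Phi(M) \cong \Hom_{\Ac}(W, M)$
    for the $(\Ac, \Bc)$-bimodule $W = \Phi(\Ac^{*})^{*}$.
  \item If $\Phi$ is right exact, then
    $\Phi(M)^{*} \cong \Hom_{\Ac}(M, W)$ for the $(\Ac, \Bc)$-bimodule
    $W = \Phi(\Ac)^{*}$.
  \end{enumerate}
\end{lemma}

Let $S$ be the nilpotent Jordan block of size $n$. Together with its
transpose $S^{\top}$, it generates the full matrix algebra. Given linear
operators $y_{1}, \dots, y_{n}$ on a space $M$, we call the three
operators
\[
  S, \qquad S^{\top}, \qquad \diag(y_{1}, \dots, y_{n})
\]
on $M^{n}$ their \emph{packing}.

\begin{lemma}\label{lemma:packing}
  \leavevmode
  \begin{enumerate}
  \item The linear maps $M^{n} \to N^{n}$ that intertwine two packings
    are the maps $\diag(f, \dots, f)$, where $f : M \to N$ intertwines
    the original operators.
  \item Let $M$ be a left or right $A$-module having $A$ as a direct
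    summand, and let $y_{1}, \dots, y_{n}$ span $\End_{A}(M)$. Then the
    operators on $M^{n}$ that commute with the packing are exactly the
    multiplications by elements of $A$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The first statement holds because $S$ and $S^{\top}$ generate the
  matrix algebra. For the second one, say $M$ is a left module, and let
  $f$ commute with $\End_{A}(M)$. Then $f$ preserves the summand $A$, so
  $a = f(1) \in A$. Every $x \in M$ is $y(1)$ for some
  $y \in \End_{A}(M)$, and then $f(x) = y(a) = a x$.
\end{proof}

For a vector $m = (m_{0}, \dots, m_{6})$ of positive integers, consider
the square matrices divided in $7 \times 7$ blocks, with diagonal blocks
of sizes $m_{0}, \dots, m_{6}$. Let $A(m)$ be the algebra of those
matrices whose non-zero blocks all lie on the diagonal or in the block
row of index $0$. We write $\epsilon_{0}, \dots, \epsilon_{6}$ for the
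identities of the diagonal blocks. For $1 \le i \le 6$, the block
$J_{i} = \epsilon_{0} A(m) \epsilon_{i}$ is an ideal, and
$J_{i} J_{l} = 0$ for all $i, l$.

Set $\Lambda = A(1, \dots, 1)$. This is the path algebra of the quiver
with six arrows $i \to 0$. Thus a $\Lambda$-module $X$ is a family of
spaces $X_{0}, \dots, X_{6}$ with linear maps $X_{i} \to X_{0}$.

Let $r = m_{0} + \dots + m_{6}$, and let $\epsilon \in M_{r}(\Lambda)$
be the diagonal matrix in which each idempotent $\epsilon_{v}$ of
$\Lambda$ occurs $m_{v}$ times. Then
$A(m) \cong \epsilon M_{r}(\Lambda) \epsilon$, and
\begin{equation}\label{eq:morita}
  X \mapsto X[m] = \epsilon X^{r}
  = \bigoplus_{v} k^{m_{v}} \otimes X_{v}
\end{equation}
is a Morita equivalence from $\md \Lambda$ to $\md A(m)$.

\begin{definition}
  Let $\sigma_{1}, \sigma_{2}, \sigma_{3}$ be operators on a space $M$.
  Define a $\Lambda$-module by $X_{0} = M \oplus M$ and
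  $X_{1} = \dots = X_{6} = M$, where the six maps send $x$ to
  \[
    (x, 0), \quad (0, x), \quad (x, x), \quad
    (x, \sigma_{1} x), \quad (x, \sigma_{2} x), \quad (x, \sigma_{3} x).
  \]
  The non-zero modules isomorphic to one of these are called
  \emph{standard}, and so are the corresponding $A(m)$-modules $X[m]$.
\end{definition}

The first three maps force a homomorphism between two such modules to be
one and the same linear map $f$ on $X_{1}, X_{2}, X_{3}$, and
$f \oplus f$ on $X_{0}$. The last three say that it is $f$ on
$X_{4}, X_{5}, X_{6}$ as well, and that $f$ intertwines the
$\sigma$'s. We obtain the following facts on standard $A(m)$-modules
$X, Y$, for $1 \le i \le 6$.
\begin{enumerate}
\item[(S1)] If $0 \ne a \in J_{i}$, then $a Y \ne 0$.
\item[(S2)] If $y \in Y$ and $J_{i} y = 0$, then $\epsilon_{i} y = 0$.
\item[(S3)] If $f : X \to Y$ is a non-zero homomorphism, then
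  $\epsilon_{i} f \ne 0$.
\end{enumerate}

\begin{lemma}\label{lemma:wild}
  For every finitely generated algebra $\Sigma$ there is an exact, fully
  faithful functor $j : \md \Sigma \to \md \Lambda$ that takes non-zero
  modules to standard modules.
\end{lemma}

\begin{proof}
  Given a $\Sigma$-module, pack the operators by which a fixed set of
  generators acts, and form the associated $\Lambda$-module. Now apply
  Lemma~\ref{lemma:packing}(1).
\end{proof}

\section{Some linear tools}
\label{sec:tools}

\begin{definition}
  The vector $m$ is \emph{admissible} if its entries are pairwise
  distinct multiples of $2p$. A \emph{triple} $(A, X, Y)$ consists of an
  algebra $A \cong A(m)$, with $m$ admissible, and two standard
  $A$-modules $X, Y$, of which $Y$ is a brick.
\end{definition}

In this section we fix a triple, and we set
\[
  H = A^{\times} / k^{\times}, \qquad B = \Hom(X, Y).
\]
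The group $H$ acts on $B$ by $b \mapsto g b g^{-1}$. We write $B^{H}$
for the space of fixed points. The groups $U_{i} = 1 + J_{i}$ are
regarded as subgroups of $H$.

\begin{lemma}\label{lemma:complete}
  The group $H$ is complete, and each of its non-trivial normal
  subgroups contains some $U_{i}$. The group $A^{\times}$ has no
  non-trivial $p$-quotient.
\end{lemma}

\begin{proof}
  We have $H = U \rtimes L$, where
  $U = U_{1} \times \dots \times U_{6}$ and
  $L = (\prod_{v} \GL(m_{v}, p)) / k^{\times}$. We identify $U$ with the
  space of $m_{0} \times (m_{1} + \dots + m_{6})$ matrices, on which $L$
  acts faithfully by
  \[
    u \mapsto g_{0} \, u \, \diag(g_{1}, \dots, g_{6})^{-1}.
  \]
  The $U_{i}$ are irreducible $L$-modules of distinct orders, and
  $C_{H}(U) = U$. Hence the $U_{i}$ are the minimal normal subgroups of
  $H$, they are characteristic, and $Z(H) = 1$. The element
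  $z = (-1, 1, \dots, 1)$ inverts $U$, so the abelianization of
  $A^{\times}$ is $(k^{\times})^{7}$.

  Let $\theta \in \Aut(H)$. Its restriction to $U$ normalizes
  $L \le \GL(U)$. The components of $L$ are the groups $\SL(m_{v}, p)$,
  which have distinct orders. So $\theta|_{U}$ normalizes
  $\SL(m_{0}, p)$, and also its linear span, which is the algebra of all
  left multiplications on $U$. By the Skolem--Noether theorem, after
  changing $\theta$ by an inner automorphism we may assume that
  $\theta|_{U}$ commutes with this algebra. Then it is a right
  multiplication, by a matrix which is block diagonal because the
  $U_{i}$ are preserved. Thus $\theta|_{U} \in L$.

  After a further change, $\theta$ is trivial on $U$, and hence on
  $H/U$. It is then given by a crossed homomorphism $L \to U$. Since $z$
  is central in $L$ and inverts $U$, we have $H^{1}(L, U) = 0$, and
  $\theta$ is inner.
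\end{proof}

Define
\[
  A' = \End_{A}(X)^{\op}, \qquad X' = B / [B, H], \qquad Y' = B^{H}.
\]
The algebra $A'$ acts on $B$ by composition on the right. This action
commutes with $H$, so $X'$ and $Y'$ are $A'$-modules.

\begin{lemma}\label{lemma:commutant}
  \leavevmode
  \begin{enumerate}
  \item $X' \cong \Hom_{A}(Y, X)^{*}$, $Y' = \Hom_{A}(X, Y)$, and
    $B^{H} \le [B, H]$.
  \item $\End_{H}(B) = A' \oplus I$, where $I$ consists of the linear
    maps $B \to B^{H}$ that vanish on $[B, H]$. Consequently
    \[
      \Aut_{H}(B) = (1 + I) \rtimes (A')^{\times},
    \]
    and $1 + I \cong \Hom(X', Y')$ as a module for $(A')^{\times}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $a, b \in A$ be matrix units. All blocks have size at least $4$,
  so there is a permutation matrix $u \in A$ such that the row indices
  of $u^{-1} a$ and $u^{-1} b$ differ from the column indices of $a$ and
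  $b$. Every product of two factors taken from $u^{-1} a, u^{-1} b$ is
  then zero. Therefore $u$, $u + a$, $u + b$ and $u + a + b$ are units.
  In particular $A^{\times}$ spans $A$. Moreover the identity
  \[
    a \otimes b + b \otimes a
    =
    (u + a + b)^{\otimes 2} - (u + a)^{\otimes 2}
    - (u + b)^{\otimes 2} + u^{\otimes 2}
  \]
  shows that the elements $g \otimes g$, for $g \in A^{\times}$, span
  the space of symmetric tensors in $A \otimes A$.

  (1) As $A^{\times}$ spans $A$, we have $B^{H} = \Hom_{A}(X, Y)$. The
  linear forms on $B$ are the maps $b \mapsto \tr(b s)$, with
  $s \in \Hom(Y, X)$. Such a form vanishes on $[B, H]$ if and only if
  $s \in \Hom_{A}(Y, X)$. In this case $f s$ is a scalar on the brick
  $Y$ for every $f \in B^{H}$. Since $p$ divides $\dim Y$, we get
  $\tr(f s) = 0$. Thus $B^{H} \le [B, H]$.

  (2) We claim that
  \begin{equation}\label{eq:SW}
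    \End_{A^{\times}}(X \otimes Y)
    =
    \bigl( \End_{A}(X) \otimes \End_{A}(Y) \bigr)
    \oplus
    \bigl( \Hom_{A}(X, Y) \otimes \Hom_{A}(Y, X) \bigr),
  \end{equation}
  where $f \otimes s$ in the second summand acts by
  $x \otimes y \mapsto s(y) \otimes f(x)$.

  The $m_{v}$ are even, so $A = M_{2}(\bar{A})$, $X = \bar{X}^{2}$ and
  $Y = \bar{Y}^{2}$ for $\bar{A} = A(m/2)$. Let $e_{il}$ be the matrix
  units of $M_{2}(k)$, and set $W_{il} = e_{ii} X \otimes e_{ll} Y$. An
  element $\xi$ of the left-hand side of~\eqref{eq:SW} commutes with all
  symmetric tensors. It is determined by its restriction to $W_{12}$,
  because $(e_{i1} + e_{l2})^{\otimes 2}$ maps $W_{12}$ onto $W_{il}$.
  For $a, b \in \bar{A}$, it commutes with
  \[
    a e_{11} \otimes b e_{22} + b e_{22} \otimes a e_{11}.
  \]
  This operator acts as $a \otimes b$ on $W_{12}$, as $b \otimes a$ on
  $W_{21}$, and as zero on $W_{11}$ and $W_{22}$. If we exchange the two
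  factors of $W_{21}$, it follows that $\xi|_{W_{12}}$ is a homomorphism
  of $\bar{A} \otimes \bar{A}$-modules
  \[
    \bar{X} \otimes \bar{Y}
    \to
    (\bar{X} \otimes \bar{Y}) \oplus (\bar{Y} \otimes \bar{X}).
  \]
  By~\eqref{eq:tensor} and Morita equivalence, restriction to $W_{12}$
  maps the right-hand side of~\eqref{eq:SW} bijectively onto the space
  of these homomorphisms. This proves the claim.

  Now consider the $A^{\times}$-equivariant linear isomorphism
  \[
    \End(X) \otimes \End(Y) \to \End(B),
    \qquad
    \eta \otimes \zeta \mapsto (b \mapsto \zeta b \eta).
  \]
  It takes the first summand of~\eqref{eq:SW} to $A'$, because $Y$ is a
  brick. It takes the operator $x \otimes y \mapsto s(y) \otimes f(x)$
  to $b \mapsto \tr(b s) f$, as one checks on maps $f, s$ of rank one.
  So it takes the second summand to $I$. Finally, $I$ is an ideal, and
  $I^{2} = 0$ by~(1).
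\end{proof}

The next lemma will allow us to recognize $B$ inside a larger group.

\begin{lemma}\label{lemma:faithful}
  \leavevmode
  \begin{enumerate}
  \item If $M$ is a normal subgroup of $H$ with $[B, M, M] = 0$, then
    $M = 1$. In particular, $H$ is faithful on $B$.
  \item If $C \le B$ is a submodule with $[C, H] \cap B^{H} \ne 0$, then
    $H$ is faithful on $C$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Let $0 \ne a \in J_{i}$. The element $g = 1 + a$ sends $b$ to
  $(1 + a) b (1 - a)$, so $(g - 1)^{2}$ sends $b$ to $-2 a b a$. By~(S1)
  this is non-zero for some $b$. Hence $M$ contains no $U_{i}$, and
  $M = 1$ by Lemma~\ref{lemma:complete}.

  (2) Otherwise some $U_{i}$ centralizes $C$, that is, $a b = b a$ for
  all $a \in J_{i}$ and $b \in C$. For $g \in A^{\times}$ we have
  $a g \in J_{i}$, and so
  \[
    a (g b - b g) = b (a g) - (b a) g = 0.
  \]
  By~(S2), $\epsilon_{i} (g b g^{-1} - b) = 0$. Thus
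  $\epsilon_{i} f = 0$ for all $f \in [C, H]$, against~(S3).
\end{proof}

\section{Computing $\Aut(G)$}
\label{sec:aut}

\begin{definition}\label{def:type}
  Let $(A, X, Y)$ be a triple. A finite group $G$ is \emph{of type}
  $(A, X, Y)$ if $G = B \rtimes R$, where $R$ acts through an
  epimorphism $\pi : R \to H$, with kernel $N$, and the following hold.
  \begin{enumerate}
  \item[(R1)] $Z(N)$ has order $1$ or $p$, and lies in
    $Z(R) \cap [N, N]$.
  \item[(R2)] Every crossed homomorphism $R \to B$ has its values in
    $[B, H]$.
  \item[(R3)] Every homomorphism $R \to Z(R)$ is trivial.
  \end{enumerate}
\end{definition}

Since $Z(H) = 1$, for such a group we have $Z(R) = Z(N)$ and
\begin{equation}\label{eq:centre}
  Z(G) = B^{H} \times Z(R).
\end{equation}
Note that (R2) and (R3) follow from (R1) when $R$ has no non-trivial
$p$-quotient, because a crossed homomorphism $R \to B$ induces a
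homomorphism $R \to B / [B, H]$.

\begin{proposition}\label{prop:step}
  Let $G$ be of type $(A, X, Y)$, and suppose that $(A', X', Y')$ is
  again a triple.

  Then $\Aut(G) = B' \rtimes R'$ is of type $(A', X', Y')$, with
  $Z(R') = 1$. Moreover $\Size{\Aut(G)} > \Size{G}$.
\end{proposition}

\begin{proof}
  We regard $H$ as a subgroup of $\GL(B)$, and extend $\pi$ to $G$ by
  $\pi(B) = 1$. Its kernel becomes $C_{G}(B) = B \times N$.

  We first show that $B \times N$ is characteristic in $G$. Let
  $\alpha \in \Aut(G)$. The subgroup $\alpha(B)$ is abelian and normal,
  so $[B, \alpha(B), \alpha(B)] = 1$. By Lemma~\ref{lemma:faithful}(1),
  $\alpha(B) \le B \times N$. The projection $B \times N \to B$ commutes
  with conjugation by $G$. Let $C$ be the image of $\alpha(B)$ under it.
  By Lemma~\ref{lemma:commutant}(1),
  \[
    \alpha(B^{H}) \le Z(G) \cap [\alpha(B), G].
  \]
  Now $B^{H} = Y'$ is a standard module, so it has more than $p$
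  elements, while $\Size{Z(R)} \le p$. By~\eqref{eq:centre}, the
  projection of $\alpha(B^{H})$ is a non-zero subgroup of
  $B^{H} \cap [C, H]$. Thus $H$ is faithful on $C$ by
  Lemma~\ref{lemma:faithful}(2), and
  \[
    \alpha(B \times N) = C_{G}(\alpha(B)) \le C_{G}(C) = B \times N.
  \]

  It follows that the centre $B \times Z(R)$ of $B \times N$ is
  characteristic in $G$. So is its intersection with the derived
  subgroup $[N, N]$ of $B \times N$, which is $Z(R)$. Hence $\alpha(B)$
  is a complement to $Z(R)$ in $B \times Z(R)$, and is normal in $G$. It
  is therefore the graph of a homomorphism $\eta : B \to Z(R)$ that
  vanishes on $[B, H]$. Each such $\eta$ defines an automorphism
  $b r \mapsto b \, \eta(b) r$ of $G$, and these automorphisms form a
  group
  \[
    \Ec \cong \Hom(X', Z(R)).
  \]
  We have shown that $\Aut(G)$ is the product of $\Ec$ and the
  stabilizer of $B$. These two subgroups intersect trivially.

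  We now determine the stabilizer of $B$. The automorphisms that are
  trivial on $B$ and on $G/B$ are the maps $b r \mapsto b \, c(r) r$,
  for $c$ a crossed homomorphism $R \to B$. They form an elementary
  abelian group $\Zc$. A complement to $\Zc$ in the stabilizer consists
  of the pairs $(\beta, \rho) \in \GL(B) \times \Aut(R)$ such that
  \begin{equation}\label{eq:compatible}
    \beta \pi(r) \beta^{-1} = \pi(\rho(r))
    \qquad \text{for all $r \in R$.}
  \end{equation}
  In such a pair $\rho$ belongs to
  \[
    K = \Set{ \rho \in \Aut(R) : \rho(N) = N }.
  \]
  Since $H$ is complete, each $\rho \in K$ induces on $H$ the
  conjugation by a unique element $h(\rho)$, and $h : K \to H$ is a
  homomorphism. Condition~\eqref{eq:compatible} says that
  $h(\rho)^{-1} \beta \in \Aut_{H}(B)$. So the complement is
  $K \times \Aut_{H}(B)$, where $K$ is embedded by
  $\rho \mapsto (h(\rho), \rho)$. The group $K$ contains $\Inn(R)$, and
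  by~(R3) the centralizer of $\Inn(R)$ in $\Aut(R)$ is trivial. Hence
  $Z(K) = 1$.

  The complement normalizes $\Ec$. The groups $\Ec$, $\Zc$ and $1 + I$
  commute with one another, for the following reasons. The elements of
  $\Ec$ and of $I$ vanish on $[B, H]$, which contains the values of the
  elements of $I$ and, by~(R2), those of the elements of $\Zc$. The
  elements of $\Zc$ restrict to homomorphisms on $N$, so they vanish on
  $Z(R) \le [N, N]$. Writing $M = \Ec \times \Zc$ and $B' = 1 + I$, we
  obtain from Lemma~\ref{lemma:commutant}(2)
  \[
    \Aut(G) = B' \rtimes R',
    \qquad
    R' = M \rtimes \bigl( K \times (A')^{\times} \bigr).
  \]
  Here $B' \cong \Hom(X', Y')$, and $R'$ acts on it through the natural
  epimorphism onto $H' = (A')^{\times} / k^{\times}$. The kernel of this
  epimorphism is
  \[
    N' = M \rtimes (K \times k^{\times}).
  \]

  A scalar $\lambda \in k^{\times}$ acts as $\lambda$ on $\Zc$, which is
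  non-zero, and as $\lambda^{-1}$ on $\Ec$. An element of $Z(N')$ has
  trivial component in $K$, as $Z(K) = 1$. It has trivial component in
  $M$, as it commutes with $-1$. It is then a scalar that centralizes
  $\Zc$. So $Z(N') = 1$, whence $Z(R') = 1$, and (R1) and~(R3) hold
  for~$R'$.

  To prove~(R2), let $c : R' \to B'$ be a crossed homomorphism. The
  induced homomorphism $R' \to B' / [B', H']$ is trivial on
  $(A')^{\times}$ by Lemma~\ref{lemma:complete}. It is trivial on $M$,
  which is inverted by $-1$. Finally, let $\rho \in K$ and
  $g \in (A')^{\times}$. These elements commute, and $\rho$ acts
  trivially on $B'$, so
  \[
    c(\rho) + c(g) = c(\rho g) = c(g \rho) = c(g) + g \, c(\rho).
  \]
  Thus $c(\rho) \in (B')^{H'} \le [B', H']$, by
  Lemma~\ref{lemma:commutant}(1) for the triple $(A', X', Y')$.

  As to the orders, we have $\Size{\Zc} \ge \Size{B / B^{H}}$ and
  $\Size{K} \ge \Size{R / Z(R)}$. Since $X' \ne 0$, we also have
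  $\Size{B'} \ge \Size{B^{H}}$ and $\Size{\Ec} \ge \Size{Z(R)}$.
  Therefore $\Size{\Aut(G)} \ge \Size{G} \cdot \Size{(A')^{\times}}$.
\end{proof}

\section{Groups of Class Two}
\label{sec:two}

Recall that a finite $p$-group is \emph{special} if its centre, derived
subgroup and Frattini subgroup coincide and are elementary abelian. This
section is devoted to the proof of

\begin{proposition}\label{prop:two}
  For every triple $(A, X, Y)$ there is a special $p$-group $P$ of
  exponent $p^{2}$ such that $\Aut(P)$ is of type $(A, X, Y)$, and
  $\Size{\Aut(P)} > \Size{P}$.
\end{proposition}

\subsection{The group}

Pack a spanning set of $\End_{A}(A \oplus X \oplus Y)$, and form the
associated standard $\Lambda$-module. Let $F$ be its space at the vertex
$0$, and denote the images of its six maps by
$E_{3}, E_{4}, E_{6}, E_{7}, E_{8}, E_{9}$. As an $A$-module, $F$ is a
direct sum of copies of $A \oplus X \oplus Y$. Let $E_{1} \cong X$ and
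$E_{2} \cong Y$ be summands of the first copy. Put
\[
  L = \Set{1, 2, 3, 4, 6, 7, 8, 9} \subseteq \Z / 10 \Z.
\]
The $E_{i}$, for $i \in L$, are $A$-submodules that span $F$, and each
has dimension greater than $10$. By Lemma~\ref{lemma:packing}(2), the
stabilizer in $\GL(F)$ of all of them is $A^{\times}$.

Let $E$ be the external direct sum of the $E_{i}$, and let
$F_{0}, F_{5}$ be two new copies of $E_{1} \oplus E_{2}$. Take new basis
vectors $t_{i}, w_{i}$, for $i \in \Z / 10 \Z$, and set
\[
  V = \Span{t_{0}, \dots, t_{9}} \oplus E,
  \qquad
  W = \Span{w_{0}, \dots, w_{9}} \oplus F \oplus F_{0} \oplus F_{5}.
\]
Define an alternating map $[\ ,\ ] : V \times V \to W$ as follows.
\begin{itemize}
\item $[t_{i}, t_{i+1}] = w_{i}$, and $[t_{i}, t_{l}] = 0$ if
  $l \ne i \pm 1$.
\item $[E, E] = 0$.
\item For $i \in L$, the map $[t_{i}, -]$ is the inclusion
  $E_{i} \to F$ on $E_{i}$, and is zero on the other summands of $E$.
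\item For $i = 0, 5$, the map $[t_{i}, -]$ is the identification
  $E_{1} \oplus E_{2} \to F_{i}$, and is zero on the other summands of
  $E$.
\end{itemize}
This map has zero radical, and its values span $W$. Let $V_{1}$ be
spanned by $E$ and the $t_{i}$ with $i \ne 2$. Define a linear map
$\phi : V \to W$ by
\[
  \phi(t_{2}) = w_{0}, \qquad \phi(V_{1}) = 0.
\]

The abelian group
\begin{equation}\label{eq:Lie}
  \Lie = (\Z / p^{2} \Z \oplus V_{1} \oplus W) / \Span{(p, 0, -w_{0})}
\end{equation}
contains $W$, and $\Lie / W = V$ if we identify the class of $(1, 0, 0)$
with $t_{2}$. Multiplication by $p$ induces $\phi$, and the alternating
map makes $\Lie$ a Lie ring of class two. By the Baer
correspondence~\cite{Baer}, the product
$x y = x + y + \frac{1}{2} [x, y]$ turns $\Lie$ into a group $P$ with
the same automorphisms, in which powers are multiples and commutators
are brackets. Thus $P$ is special, of exponent $p^{2}$.

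Let $\Gamma \le \GL(V) \times \GL(W)$ be the group of pairs that respect
$[\ ,\ ]$ and $\phi$. The natural map $\Aut(P) \to \Gamma$ has kernel
$\Hom(V, W)$, the group of central automorphisms. It also has a section.
Indeed, $\gamma \in \Gamma$ preserves $V_{1} = \ker \phi$. Write
$\gamma t_{2} = \tau t_{2} + u$ with $u \in V_{1}$, so that
$\gamma w_{0} = \tau w_{0}$. Since $\tau^{p}$ is well defined modulo
$p^{2}$, the formula
\[
  (x, v, w) \mapsto (\tau^{p} x, \ \gamma v + x u, \ \gamma w)
\]
defines an action of $\Gamma$ on~\eqref{eq:Lie} by Lie ring
automorphisms. Hence
\begin{equation}\label{eq:AutP}
  \Aut(P) = \Hom(V, W) \rtimes \Gamma,
\end{equation}
and in particular $\Size{\Aut(P)} > \Size{P}$.

\subsection{The group $\Gamma$}

The group $A^{\times}$ acts on $E, F, F_{0}, F_{5}$, and we let it fix
the $t_{i}$ and $w_{i}$. The group
\[
  \Delta = \Set{ (\tau_{0}, \dots, \tau_{9}) \in (k^{\times})^{10} :
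    \tau_{2} = \tau_{0} \tau_{1} }
\]
acts by scalars on the various summands, as follows:
\begin{equation}\label{eq:weights}
  \begin{array}{c|c|c|c|c|c}
    \text{summand} & t_{i} & E_{i} & w_{i} & F &
    \text{copy of $E_{i}$ in $F_{l}$}
    \\ \hline
    \text{scalar} & \tau_{i} & \tau_{i}^{-1} & \tau_{i} \tau_{i+1} & 1 &
    \tau_{l} \tau_{i}^{-1}
  \end{array}
\end{equation}
This embeds $A^{\times} \times \Delta$ in $\Gamma$. Let $\Gamma_{0}$
consist of the elements of $\Gamma$ that fix $E$ pointwise and act
trivially on $V/E$. These also fix $[V, E] = F \oplus F_{0} \oplus F_{5}$
pointwise.

\begin{lemma}\label{lemma:Gamma}
  $\Gamma = \Gamma_{0} \rtimes (A^{\times} \times \Delta)$. Moreover,
  for $\gamma \in \Gamma_{0}$ and all $i$,
  \[
    \gamma t_{i} - t_{i} \in \bigoplus_{l \in L \setminus \Set{1, 2}} E_{l},
    \qquad
    \gamma w_{i} - w_{i} \in F.
  \]
\end{lemma}

\begin{proof}
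  If $v \in E$, then $\dim [v, V] \le 10$. If $v \notin E$, then
  $[v, -]$ is injective on some $E_{i}$, and so $\dim [v, V] > 10$. Thus
  $\Gamma$ preserves $E$. It therefore acts on $V/E$ and $W / [V, E]$,
  which have the $t_{i}$ and the $w_{i}$ as bases.

  We work for a moment in these quotients. For $x = \sum x_{i} t_{i}$ we
  have
  \[
    [x, t_{l}] = x_{l-1} w_{l-1} - x_{l+1} w_{l}.
  \]
  The image of $[x, -]$ has dimension $2$ if $x$ is a non-zero multiple
  of some $t_{i}$. For every other $x \ne 0$ it has dimension at least
  $3$. In fact, if two indices in the support of $x$ have the same
  parity, then $[x, t_{l}] \ne 0$ for three values of $l$ of the other
  parity, and these vectors have disjoint supports. If the support
  consists of two indices $i, l$ of opposite parity, then the image
  contains $w_{i-1}, w_{i}, w_{l-1}, w_{l}$.

  So every $\gamma \in \Gamma$ permutes the lines $\Span{t_{i}}$ of
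  $V/E$, and it does so by a symmetry of the decagon $\Z / 10 \Z$. Since
  $\gamma$ respects $\phi$, this symmetry fixes the vertex $2$ and the
  edge $\Set{0, 1}$. It is therefore the identity. Thus
  $\gamma t_{i} \equiv \tau_{i} t_{i} \pmod{E}$, with
  $\tau_{2} = \tau_{0} \tau_{1}$.

  Multiplying by an element of $\Delta$, we may assume that all
  $\tau_{i} = 1$. Then $\gamma [t_{i}, e] = [t_{i}, \gamma e]$ for
  $e \in E$. Now $E_{i}$ is the common kernel in $E$ of the maps
  $[t_{l}, -]$, for $l \in L \setminus \Set{i}$. So $\gamma$ preserves
  each $E_{i} \le E$, and acts in the same way on its image in $F$. Hence
  $\gamma$ acts on $F$ and on $E$ as an element of $A^{\times}$. This
  proves the first statement.

  Let $\gamma \in \Gamma_{0}$, and write $\gamma t_{i} = t_{i} + e_{i}$.
  Given $i$, choose $l \in \Set{0, 5}$ different from $i$ and
  $i \pm 1$. From $[t_{i}, t_{l}] = 0$ we get
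  $[t_{i}, e_{l}] = [t_{l}, e_{i}]$. The right-hand side lies in
  $F_{l}$, and the left-hand side lies in another summand of $W$. So
  $[t_{l}, e_{i}] = 0$, which means that $e_{i}$ has no components in
  $E_{1}$ and $E_{2}$. It follows that
  \[
    \gamma w_{i} - w_{i} = [t_{i}, e_{i+1}] - [t_{i+1}, e_{i}] \in F.
    \qedhere
  \]
\end{proof}

\subsection{The type of $\Aut(P)$}

Identify $X$ with $E_{1} \le V$, and $Y$ with the copy of $E_{2}$ in
$F_{0}$. Let $\widetilde{V}$ and $\widetilde{W}$ be the sums of the
remaining summands of $V$ and $W$ listed in~\eqref{eq:weights}. By
Lemma~\ref{lemma:Gamma}, $\Gamma$ preserves the decompositions
$V = X \oplus \widetilde{V}$ and $W = Y \oplus \widetilde{W}$. Hence
\[
  \Hom(V, W) = B \oplus M,
  \qquad
  M = \Hom(X, \widetilde{W}) \oplus \Hom(\widetilde{V}, W),
\]
as $\Gamma$-modules. The group $\Gamma_{0}$ is trivial on $X$ and $Y$,
and $\Delta$ acts on both of them as
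$\tau_{1}^{-1} = \tau_{0} \tau_{2}^{-1}$. So~\eqref{eq:AutP} becomes
$\Aut(P) = B \rtimes R$, where $R = M \rtimes \Gamma$ acts on $B$
through $H$, with kernel
\[
  N = M \rtimes \bigl( \Gamma_{0} \rtimes (k^{\times} \times \Delta) \bigr).
\]
Note that $\phi$ is an element of $M$ that is central in $R$. It is the
power automorphism $g \mapsto g^{1+p}$ of $P$.

We claim that the fixed points of $k^{\times} \times \Delta$ on $M$ are
the multiples of $\phi$. Consider a summand of $V$ and a summand of $W$
from~\eqref{eq:weights} that afford the same character. The action of
$k^{\times}$ shows that the first one is some $\Span{t_{s}}$ if and only
if the second one is some $\Span{w_{i}}$. The quotient of the two
scalars in~\eqref{eq:weights} is thus one of the monomials
\[
  \tau_{i} \tau_{i+1} \tau_{s}^{-1},
  \qquad
  \tau_{s},
  \qquad
  \tau_{l} \tau_{i}^{-1} \tau_{s},
\]
where in the last one $l \in \Set{0, 5}$ and $i, s \in L$. Each of these
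has total degree $1$, and exponents in $\Set{-1, 0, 1}$. A monomial is
trivial on $\Delta$ only if its exponents agree modulo $p - 1$ with
those of a power of $\tau_{0} \tau_{1} \tau_{2}^{-1}$. Comparing total
degrees, we may take the first power. Since $p - 1 \ge 4$, our monomial
equals $\tau_{0} \tau_{1} \tau_{2}^{-1}$. The two summands are therefore
$\Span{t_{2}}$ and $\Span{w_{0}}$, or $X$ and $Y$. This proves the
claim.

The group $\Gamma$ is faithful on $M$. In fact, an element that is
trivial on $\Hom(\widetilde{V}, W)$ acts by the same scalar on
$\widetilde{V}$ and $W$. This scalar is $1$ because
$[t_{0}, t_{1}] = w_{0}$, and then the element is also trivial on $X$,
where $[t_{1}, -]$ is injective. So $Z(N) \le M$, and the claim yields
$Z(N) = \Span{\phi}$.

Next, take $0 \ne e \in E_{3}$. Among the $t_{i}$, only $t_{3}$ has a
non-zero bracket with $e$. Hence there is $\gamma \in \Gamma_{0}$ such
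that
\[
  \gamma t_{2} = t_{2} + e,
  \qquad
  \gamma w_{2} = w_{2} - [t_{3}, e],
\]
while all other $t_{i}$ and $w_{i}$ are fixed. Choose
$f : V \to \Span{w_{0}}$ with $f(e) = w_{0}$, vanishing on all $t_{i}$
and on the $E_{i}$ with $i \ne 3$. Then $f \in M$ and
$\gamma^{-1} f \gamma - f = \phi$. So $\phi \in [N, N]$, and (R1) holds.

Finally, $R$ has no non-trivial $p$-quotient. Indeed, this is true of
$A^{\times} \times \Delta$. The group $\Gamma_{0}$ embeds in
$\Hom(V/E, E)$, and is inverted by $-1 \in A^{\times}$. And
\[
  M = [M, k^{\times} \times \Delta] \oplus \Span{\phi} \le [R, R].
\]
So (R2) and (R3) hold, and Proposition~\ref{prop:two} is proved.

\section{A Self-Reproducing Pair}
\label{sec:bimodule}

We now look for triples on which the passage from $(A, X, Y)$ to
$(A', X', Y')$ can be iterated.

Let $T$ be a $(\Lambda, \Lambda)$-bimodule. For a $\Lambda$-module $Y$,
the right action on $T$ makes both $\Hom_{\Lambda}(T, Y)$ and
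$\Hom_{\Lambda}(Y, T)^{*}$ into left $\Lambda$-modules. With the
notation of~\eqref{eq:morita}, and with $T^{r}$ regarded as a space of
rows, define the left $\Lambda$-module
\[
  T_{m} = T^{r} \epsilon = \bigoplus_{v} (T \epsilon_{v})^{m_{v}}.
\]
Suppose the right action gives $\End_{\Lambda}(T)^{\op} = \Lambda$. Then
$\End_{\Lambda}(T_{m})^{\op} = \epsilon M_{r}(\Lambda) \epsilon = A(m)$,
and as $A(m)$-modules
\begin{equation}\label{eq:derived}
  \begin{aligned}
    \Hom_{\Lambda}(T_{m}, Y) &\cong \Hom_{\Lambda}(T, Y)[m],
    \\
    \Hom_{\Lambda}(Y, T_{m})^{*} &\cong
    \bigl( \Hom_{\Lambda}(Y, T)^{*} \bigr)[m].
  \end{aligned}
\end{equation}

\begin{proposition}\label{prop:quine}
  Let $\Dc$ be a finite-dimensional algebra, let $\psi$ be a left exact
  functor from $\md \Dc$ to itself, and let $m$ be admissible.

  There are a $(\Lambda, \Lambda)$-bimodule $T$ and a functor
  $D \mapsto Y(D)$ from $\md \Dc$ to $\md \Lambda$ with the following
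  properties.
  \begin{enumerate}
  \item $\End_{\Lambda}(T)^{\op} = \Lambda$, and all modules $T_{m'}$
    are standard.
  \item If $D$ is a brick, then $Y(D)$ is a standard brick.
  \item $\Hom_{\Lambda}(T, Y(D)) \cong Y(\psi D)$.
  \item $\Hom_{\Lambda}(Y(D), T)^{*} \cong T_{d m}$, where
    $d = \dim D \ne 0$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Add to the quiver of $\Lambda$ a vertex $\omega$ and three arrows
  $0 \to \omega$. Let $\Omega$ be the path algebra of the new quiver,
  and set $\Ac = \Omega \otimes \Dc$. Forgetting the space at $\omega$
  and the action of $\Dc$ gives an exact functor
  $\Theta : \md \Ac \to \md \Lambda$. By Lemma~\ref{lemma:watts} we have
  $\psi \cong \Hom_{\Dc}(W_{\psi}, -)$ for some bimodule $W_{\psi}$. Let
  $\Phi = \Hom_{\Ac}(\Omega \otimes W_{\psi}, -)$, a left exact functor
  from $\md \Ac$ to itself. For an $\Omega$-module $C$,
  \eqref{eq:tensor} gives
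  \begin{equation}\label{eq:Phi}
    \Phi(C \otimes D) \cong C \otimes \psi D.
  \end{equation}

  \emph{An embedding.} Let $x_{1}, \dots, x_{s}$ generate $\Ac$. Let
  $\Sigma$ be the path algebra of the quiver with three vertices and
  three arrows
  \[
    1 \xrightarrow{\ \alpha\ } 2 \xrightarrow{\ \beta\ } 3
    \xrightarrow{\ \delta\ } 1,
  \]
  together with $s$ loops at the vertex $1$, three loops at $2$, and $s$
  loops at $3$. For an $\Ac$-module $M$, let $\widetilde{M}$ be the
  $\Sigma$-module with spaces $M, 0, M$ at the vertices $1, 2, 3$, where
  $\delta$ is the identity and the loops at $1$ and $3$ act as the
  $x_{i}$. With $j$ as in Lemma~\ref{lemma:wild}, the functor
  \[
    \Psi : \md \Ac \to \md \Lambda, \qquad \Psi(M) = j(\widetilde{M}),
  \]
  is exact and fully faithful. By Lemma~\ref{lemma:watts} there are
  $(\Ac, \Lambda)$-bimodules $W_{1}$ and $W_{3}$ such that, for all $M$,
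  \begin{equation}\label{eq:W13}
    \Hom_{\Ac}(W_{1}, M) \cong \Psi \Phi(M),
    \qquad
    \Hom_{\Ac}(M, W_{3})^{*} \cong \Theta(M).
  \end{equation}

  \emph{The bimodule.} Consider the right $\Lambda$-module
  $E = W_{1} \oplus W_{3} \oplus \Lambda$. Let $y_{1}, \dots, y_{n}$ span
  its endomorphism algebra, and put $W_{2} = E^{n}$. Define a
  $\Sigma$-module $\widetilde{T}$ with spaces $W_{1}, W_{2}, W_{3}$, as
  follows. The loops at $1$ and $3$ act as the $x_{i}$, and those at $2$
  as the packing of the $y_{i}$. The arrow $\alpha$ is the inclusion of
  $W_{1}$ in the first copy of $E$, the arrow $\beta$ is the projection
  from that copy onto $W_{3}$, and $\delta = 0$. All these maps commute
  with the right action of $\Lambda$. Hence
  \[
    T = j(\widetilde{T})
  \]
  is a $(\Lambda, \Lambda)$-bimodule. There is no circularity here,
  since $\Sigma$ and $j$ do not depend on $n$.

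  By Lemma~\ref{lemma:packing}(2), an endomorphism of the
  $\Sigma$-module $\widetilde{T}$ acts on $W_{2}$ as right
  multiplication by a unique element of $\Lambda$. It acts in the same
  way on $W_{1}$ and $W_{3}$, because $\alpha$ is injective and $\beta$
  is surjective. So $\End_{\Lambda}(T)^{\op} = \Lambda$. Each $T_{m'}$
  is the image under $j$ of a non-zero module. This proves~(1).

  A homomorphism $\widetilde{T} \to \widetilde{M}$ has components
  $(f_{1}, 0, f_{3})$. The arrow $\delta$ forces $f_{3} = 0$. The only
  remaining condition is that $f_{1}$ be $\Ac$-linear. Likewise, in a
  homomorphism $\widetilde{M} \to \widetilde{T}$ the arrow $\delta$
  forces the first component to be zero, and the third component is an
  arbitrary $\Ac$-linear map. Since $j$ is fully faithful,
  \eqref{eq:W13} yields isomorphisms of $\Lambda$-modules
  \begin{equation}\label{eq:read}
    \Hom_{\Lambda}(T, \Psi M) \cong \Psi \Phi(M),
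    \qquad
    \Hom_{\Lambda}(\Psi M, T)^{*} \cong \Theta(M).
  \end{equation}

  \emph{A description of $T$.} These formulas hold for every $M$, so we
  are free to choose $M$ in terms of $T$. Extend the $\Lambda$-module
  $T_{m}$ to an $\Omega$-module $C$ by setting $C_{\omega} = C_{0}$, and
  letting the three new arrows act, in some basis, as
  $1, S, S^{\top}$. An endomorphism of $C$ is one and the same scalar on
  $C_{0}$ and $C_{\omega}$. As the maps $C_{i} \to C_{0}$ are injective,
  it is that scalar everywhere. So $C$ is a brick. Define
  \[
    Y(D) = \Psi(C \otimes D).
  \]
  Then (2) holds, and (3) follows from~\eqref{eq:Phi}
  and~\eqref{eq:read}. Statement~(4) follows from~\eqref{eq:read},
  because $\Theta(C \otimes D) \cong (T_{m})^{d} = T_{d m}$.
\end{proof}

\section{Counter Machines}
\label{sec:machines}

A \emph{two-counter machine} has a finite set $Q$ of states. Its
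configurations are the elements $(q, a, b)$, where $q \in Q$ and the
\emph{counters} $a, b$ are non-negative integers. Each state either is a
halting state, or carries an instruction of one of the following kinds.
\begin{itemize}
\item Add $1$ to a specified counter, and go to the state $q_{1}$.
\item If a specified counter is zero, go to the state $q_{1}$; otherwise
  subtract $1$ from it, and go to the state $q_{2}$.
\end{itemize}
We include in the data an initial configuration, whose state is not a
halting one. The \emph{running time} $h \in \Set{1, 2, \dots, \infty}$
is the number of instructions executed before a halting state is
reached. M.~Minsky proved that no algorithm decides whether $h$ is
finite~\cite[Chapter~14]{Min}.

We can now state our main result.

\begin{theorem}\label{thm:main}
  Let $p > 3$ be a prime. There is an algorithm that constructs, from a
  two-counter machine, a finite special $p$-group $P$ of exponent
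  $p^{2}$ with the following properties, where $h$ is the running time
  of the machine.
  \begin{enumerate}
  \item For all integers $n$ with $0 \le n \le h$,
    \[
      Z(\Aut^{n}(P)) \ne 1
      \qquad \text{and} \qquad
      \Size{\Aut^{n}(P)} < \Size{\Aut^{n+1}(P)}.
    \]
  \item If $h$ is finite, then $Z(\Aut^{h+1}(P)) = 1$, and the tower of
    $P$ reaches a complete group.
  \end{enumerate}
\end{theorem}

We first translate the machine into a functor.

\begin{lemma}\label{lemma:machine}
  Given a two-counter machine, there are a finite-dimensional algebra
  $\Dc$, a left exact functor $\psi : \md \Dc \to \md \Dc$, and a module
  $D_{0}$, such that $D_{n} = \psi^{n} D_{0}$ is a brick for $n \le h$,
  and is zero for $n > h$.
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lemma:wild} to the algebra $\Lambda \times k$, whose
  modules are pairs. With the resulting functor $j$, define
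  $\Lambda$-modules
  \[
    C_{0} = j(0, k), \qquad C_{a+1} = j(C_{a}, 0).
  \]
  These are all bricks. Consider the left exact functors from
  $\md \Lambda$ to itself given by
  \begin{gather*}
    \up(M) = j(M, 0),
    \qquad
    \down(M) = \Hom_{\Lambda}(j(\Lambda, 0), M),
    \\
    \zero(M) = C_{0} \otimes \Hom_{\Lambda}(C_{0}, M),
  \end{gather*}
  where $j(\Lambda, 0)$ is a bimodule in the natural way. Since $j$ is
  fully faithful,
  \begin{gather*}
    \up(C_{a}) = C_{a+1},
    \qquad
    \down(C_{a+1}) \cong C_{a},
    \qquad
    \down(C_{0}) = 0,
    \\
    \zero(C_{0}) \cong C_{0},
    \qquad
    \zero(C_{a+1}) = 0.
  \end{gather*}

  Let $k^{Q}$ be the product of copies of $k$ indexed by $Q$, with
  simple modules $k_{q}$. Let $\move_{q, q_{1}}$ be the exact functor
  that sends $k_{q}$ to $k_{q_{1}}$, and the other simple modules to
  zero. Put $\Dc = k^{Q} \otimes \Lambda \otimes \Lambda$, and attach to
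  the configuration $(q, a, b)$ the brick
  $k_{q} \otimes C_{a} \otimes C_{b}$.

  Left exact functors on the three factors are represented by bimodules,
  by Lemma~\ref{lemma:watts}. The tensor product of these bimodules
  represents a left exact functor on $\md \Dc$, which we denote using
  the sign $\boxtimes$. By~\eqref{eq:tensor}, it acts on tensor products
  factor by factor. To a state $q$ with an instruction on the first
  counter we attach, according to its kind, the functor
  \[
    \move_{q, q_{1}} \boxtimes \up \boxtimes \id
  \]
  or the functor
  \[
    (\move_{q, q_{1}} \boxtimes \zero \boxtimes \id)
    \oplus
    (\move_{q, q_{2}} \boxtimes \down \boxtimes \id).
  \]
  For the second counter we exchange the last two factors. Let $\psi$ be
  the direct sum of these functors over all non-halting states. Then
  $\psi$ sends the brick of a configuration to the brick of the next
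  one, or to zero if the state is a halting one. Take for $D_{0}$ the
  brick of the initial configuration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $\Dc$, $\psi$ and $D_{n}$ from Lemma~\ref{lemma:machine}. Apply
  Proposition~\ref{prop:quine} with $m = 2 p \cdot (1, 2, \dots, 7)$.
  Define admissible vectors by
  \[
    m^{(0)} = m^{(1)} = m,
    \qquad
    m^{(n+2)} = (\dim D_{n}) \, m \quad \text{for $n \le h$.}
  \]
  For each integer $n$ with $0 \le n \le h$ we have a triple
  \[
    \mathbf{t}_{n}
    =
    \Bigl(
      A(m^{(n)}), \ \
      T_{m^{(n+1)}}[m^{(n)}], \ \
      Y(D_{n})[m^{(n)}]
    \Bigr).
  \]
  We compute its $A', X', Y'$ by Lemma~\ref{lemma:commutant}(1), Morita
  equivalence, \eqref{eq:derived} and Proposition~\ref{prop:quine}. The
  result is
  \[
    A' \cong A(m^{(n+1)}),
    \quad
    X' \cong T_{m^{(n+2)}}[m^{(n+1)}],
    \quad
    Y' \cong Y(D_{n+1})[m^{(n+1)}].
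  \]
  So $(A', X', Y')$ is the triple $\mathbf{t}_{n+1}$ if $n < h$, whereas
  $Y' = 0$ if $n = h$.

  Let $P$ be the group that Proposition~\ref{prop:two} attaches to
  $\mathbf{t}_{0}$. By Proposition~\ref{prop:step} and induction,
  $\Aut^{n+1}(P)$ is of type $\mathbf{t}_{n}$ for $0 \le n \le h$, and
  it is larger than $\Aut^{n}(P)$. For $n < h$ its centre contains
  $Y' \ne 0$, by~\eqref{eq:centre}. This proves~(1).

  Suppose $h$ is finite. Since $h \ge 1$, the group
  $\Aut^{h+1}(P) = B \rtimes R$ arises from
  Proposition~\ref{prop:step}, and so $Z(R) = 1$. We also have
  $B^{H} = Y' = 0$. By~\eqref{eq:centre} the group is centreless, and
  Wielandt's theorem~\cite{Wie} gives~(2).

  Finally, all the algebras and bimodules used to define $P$ are given
  by explicit formulas, or by solving finite systems of linear equations
  over $k$. None of them depends on knowing $h$. So the multiplication
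  table of $P$ can be computed from the machine.
\end{proof}

\begin{corollary}\label{cor:main}
  Let $p > 3$ be a prime. No algorithm decides, from the multiplication
  table of a finite special $p$-group $P$ of exponent $p^{2}$, any of
  the following:
  \begin{enumerate}
  \item whether some $\Aut^{n}(P)$ is complete;
  \item whether the sequence $\Aut^{n}(P)$ is eventually periodic, up to
    isomorphism;
  \item whether the orders $\Size{\Aut^{n}(P)}$ are bounded.
  \end{enumerate}
  Moreover, there is no computable function $f$ such that every such $P$
  whose tower reaches a complete group does so within $f(\Size{P})$
  steps.
\end{corollary}

\begin{proof}
  For the groups of Theorem~\ref{thm:main}, each of the three properties
  is equivalent to $h < \infty$. Given $f$, we could decide~(1) by
  computing the first $f(\Size{P})$ steps of the tower.
\end{proof}

Each of the three properties, when it holds, is confirmed by computing
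finitely many terms of the tower. So the three problems have exactly the
same degree of unsolvability as the halting problem.

\begin{remark}\label{rem:exponent}
  Let $P$ be a non-abelian special $p$-group of exponent $p$, with
  $V = P / Z(P)$ and $W = Z(P)$. Its Lie ring is $V \oplus W$, so $P$
  has an automorphism that acts as $-1$ on $V$ and as $1$ on $W$. This
  automorphism inverts the group $\Hom(V, W)$ of central automorphisms,
  which contains $Z(\Aut(P))$. Thus $\Aut(P)$ is centreless, and the
  tower of $P$ reaches a complete group. Hence the exponent $p^{2}$ in
  Corollary~\ref{cor:main} is the least possible.
\end{remark}

\begin{thebibliography}{GGJS26}

\bibitem[Bae38]{Baer}
R.~Baer, \emph{Groups with abelian central quotient group}, Trans.\
Amer.\ Math.\ Soc.\ \textbf{44} (1938), 357--386.

\bibitem[Bre67]{Bre}
S.~Brenner, \emph{Endomorphism algebras of vector spaces with
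distinguished sets of subspaces}, J.\ Algebra \textbf{6} (1967),
100--114.

\bibitem[Car16]{Car16}
A.~Caranti, \emph{A simple construction for a class of $p$-groups with
all of their automorphisms central}, Rend.\ Semin.\ Mat.\ Univ.\ Padova
\textbf{135} (2016), 251--258.

\bibitem[Car18]{Car18}
A.~Caranti, \emph{Multiple holomorphs of finite $p$-groups of class
two}, J.\ Algebra \textbf{516} (2018), 352--372.

\bibitem[CT22]{CT}
A.~Caranti and C.~Tsang, \emph{Finite $p$-groups of class two with a
large multiple holomorph}, arXiv:2205.15205.

\bibitem[EK17]{EK}
A.~Evseev and A.~Kleshchev, \emph{Turner doubles and generalized Schur
algebras}, Adv.\ Math.\ \textbf{317} (2017), 665--717.

\bibitem[GGJS26]{GGJS}
V.~Gould, A.~Grau, M.~Johnson and J.~Smith, \emph{The endomorphism tower
of a finite symmetric group}, arXiv:2606.24274.

\bibitem[Ham98a]{Ham}
J.D.~Hamkins, \emph{Every group has a terminating transfinite
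automorphism tower}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{126} (1998),
3223--3226.

\bibitem[Ham98b]{Ham-tall}
J.D.~Hamkins, \emph{How tall is the automorphism tower of a group?},
arXiv:math/9808094.

\bibitem[HK26]{HK}
Y.~Halevi and I.~Kaplan, \emph{An automorphism tower of length
$\kappa^{+}$}, arXiv:2609.12010.

\bibitem[HL74]{HL}
H.~Heineken and H.~Liebeck, \emph{The occurrence of finite groups in the
automorphism group of nilpotent groups of class $2$}, Arch.\ Math.\
\textbf{25} (1974), 8--16.

\bibitem[HT00]{HT}
J.D.~Hamkins and S.~Thomas, \emph{Changing the heights of automorphism
towers}, Ann.\ Pure Appl.\ Logic \textbf{102} (2000), 139--157.

\bibitem[Kas03]{Kas}
M.~Kassabov, \emph{On the automorphism tower of free nilpotent groups},
arXiv:math/0311488.

\bibitem[KM]{Kou}
E.I.~Khukhro and V.D.~Mazurov (eds.), \emph{Unsolved problems in group
theory. The Kourovka Notebook}, arXiv:1401.0300.

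\bibitem[Min67]{Min}
M.L.~Minsky, \emph{Computation: finite and infinite machines},
Prentice-Hall, Englewood Cliffs, NJ, 1967.

\bibitem[Sco64]{Scott}
W.R.~Scott, \emph{Group theory}, Prentice-Hall, Englewood Cliffs, NJ,
1964.

\bibitem[Tho85]{Tho}
S.~Thomas, \emph{The automorphism tower problem}, Proc.\ Amer.\ Math.\
Soc.\ \textbf{95} (1985), 166--168.

\bibitem[Wat60]{Watts}
C.E.~Watts, \emph{Intrinsic characterizations of some additive
functors}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{11} (1960), 5--8.

\bibitem[Wie39]{Wie}
H.~Wielandt, \emph{Eine Verallgemeinerung der invarianten Untergruppen},
Math.\ Z.\ \textbf{45} (1939), 209--244.

\end{thebibliography}

\end{document}
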